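\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\Om}{\Omega}
\newcommand{\cOm}{\overline\Omega}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Global uniqueness in the Calder\'on problem for smooth quasilinear conductivities in dimension $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Calder\'on problem for $\dv A(x,u,\nabla u)=0$ on a bounded planar domain, with measurements on an arbitrary open part of the boundary. Under the natural ellipticity and growth conditions, the Dirichlet-to-Neumann map determines a smooth real flux $A$, for all values of its arguments, up to a diffeomorphism of the domain. A scalar conductivity $\gamma(x,u,\nabla u)$ is determined uniquely. We assume no analyticity, no symmetry and no knowledge of $A$ on the boundary. Small data determine a scalar conductivity near $(u,\nabla u)=(0,0)$, but we show by an example that they do not determine an anisotropic flux there. The proof constructs a contact transformation between two equations with the same data and applies Liouville's theorem for quasiregular maps in the gradient variable.
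\end{abstract}

\section{Introduction}
Let $\Om\subset\R^2$ be a bounded connected open set with smooth boundary, and let $\Gamma\subset\p\Om$ be nonempty and open. We study the problem
\begin{equation}\label{bvp}
\dv A(x,u,\nabla u)=0\ \text{ in }\Om,\qquad u|_{\p\Om}=f,
\end{equation}
where the flux $A=A(x,s,p)$ belongs to $C^\infty(\cOm\times\R\times\R^2;\R^2)$. The quasilinear conductivity equation is the case $A=\gamma(x,s,p)p$. We assume that there are $m>1$ and $C>0$ such that, for all $(x,s,p)$ and all $\xi\in\R^2$,
\begin{itemize}
\item[(a)] $A(x,s,0)=0$,
\item[(b)] $A_p\xi\cdot\xi\ge C^{-1}(1+|p|)^{m-2}|\xi|^2$ and $|A_p|\le C(1+|p|)^{m-2}$,
\item[(c)] $|A_x|+|A_s|\le C(1+|p|)^{m-2}|p|$.
\end{itemize}
The matrix $A_p$ need not be symmetric. These are structure conditions of the natural type of Ladyzhenskaya and Ural'tseva, with constants independent of $s$. For every real $f\in C^\infty(\p\Om)$ they give a solution $u_f\in C^\infty(\cOm)$ of \eqref{bvp}, see \cite[Theorem 15.11]{GT}, and this solution is unique (Section \ref{s:lin}). With $\nu$ the outer unit normal, the local Dirichlet-to-Neumann map (DN map) is
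\[
\Lambda_A^\Gamma(f)=\nu\cdot A(x,u_f,\nabla u_f)|_\Gamma,\qquad f\in C_c^\infty(\Gamma).
\]
If $\Phi$ is a diffeomorphism of $\cOm$ with $\Phi|_\Gamma=\Id$, then a change of variables shows that
\[
(\Phi^*A)(x,s,p)=(\det D\Phi)\,(D\Phi)^{-1}A\big(\Phi(x),s,(D\Phi)^{-T}p\big)
\]
has the same local DN map as $A$. Our main result is that there is no other obstruction.

\begin{theorem}\label{t1}
Let $A_1$ and $A_2$ satisfy (a)--(c). Suppose that
\[
\Lambda^\Gamma_{A_1}(f)=\Lambda^\Gamma_{A_2}(f)\quad\text{for all }f\in C_c^\infty(\Gamma).
\]
Then there is a $C^\infty$ diffeomorphism $\Phi$ of $\cOm$ with $\Phi|_\Gamma=\Id$ such that
\[
A_1=\Phi^*A_2\quad\text{in }\cOm\times\R\times\R^2.
\]
If $A_j=\gamma_j(x,s,p)p$ with smooth scalar $\gamma_j$, then $\Phi=\Id$ and $\gamma_1=\gamma_2$ in $\cOm\times\R\times\R^2$.
\end{theorem}

The theorem fails if the constants in (b) and (c) are only locally uniform in $s$. For $\gamma=(1+s^2)^{-1}$ the function $\arctan u$ is harmonic and bounded. Every solution therefore satisfies $|\nabla u|\le C(1+u^2)/\operatorname{dist}(x,\p\Om)$, and a small perturbation of $\gamma$ with compact support outside this range does not change the DN map.

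For small data no growth conditions are needed. If $\gamma$ is smooth near $\cOm\times\{(0,0)\}$ and $\gamma(\cdot,0,0)>0$, then \eqref{bvp} with $A=\gamma p$ has a unique small solution when $\|f\|_{C^{2,\alpha}(\p\Om)}$ is small, where $0<\alpha<1$ is fixed. We denote the resulting DN map by $\Lambda_\gamma^\Gamma$.

\begin{theorem}\label{t2}
Let $\gamma_1,\gamma_2$ be real valued and smooth near $\cOm\times\{(0,0)\}$, with $\gamma_j(\cdot,0,0)>0$. Suppose that for some $\delta>0$ we have $\Lambda^\Gamma_{\gamma_1}(f)=\Lambda^\Gamma_{\gamma_2}(f)$ for all $f\in C_c^\infty(\Gamma)$ with $\|f\|_{C^{2,\alpha}(\p\Om)}<\delta$. Then $\gamma_1=\gamma_2$ in a neighborhood of $(\Om\cup\Gamma)\times\{(0,0)\}$ in $\cOm\times\R\times\R^2$.
\end{theorem}

If in addition the $\gamma_j$ are smooth on $\cOm\times\R\times\R^2$ and real analytic in $(s,p)$, it follows that they agree everywhere. For real conductivities this recovers the theorem of Liimatainen and Wu \cite{LW}, now with partial data and without their assumption that $\gamma_1$ and $\gamma_2$ agree to infinite order on $\p\Om$. For $\Gamma=\p\Om$, the conclusion of Theorem \ref{t2} also implies its hypothesis. The anisotropic version of Theorem \ref{t2} is false.

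\begin{theorem}\label{t3}
There is a flux $A=A(x,p)$ satisfying (a)--(c) with $m=2$, equal to $p$ for $x$ near $\p\Om$ and real analytic in $p$ near $p=0$, such that $A_{pp}(\cdot,0)\not\equiv0$ and $\Lambda_A^{\p\Om}(f)$ agrees with the DN map of the Laplacian for all sufficiently small $f$.
\end{theorem}

Every pullback of the flux $p$ is linear in $p$, so this $A$ is not such a pullback, even near $p=0$. Thus large data are essential in Theorem \ref{t1}. Our arguments use real changes of variables and planar topology. They do not cover complex valued conductivities, which are allowed in \cite{LW,WZ}, or dimensions $n\ge3$.

We prove Theorems \ref{t1} and \ref{t2} by linearizing once at each member of a three-parameter family of solutions. Fix an open arc $I$ whose closure is an arc in $\Gamma$, smoothly parametrized by $\tau\in[-1,1]$, and put $\Om_I=\Om\cup I$. Let $\rho=\exp(-1/(1-\tau^2))$ on $I$ and $\rho=0$ on $\p\Om\setminus I$. For $t=(t_0,t_1,t_2)\in\R^3$ set
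\[
f_t=\rho\,(t_0+t_1\tau+t_2\tau^2),\qquad u_t=u_{f_t},\qquad \mathcal J_A(t,x)=(x,u_t(x),\nabla u_t(x)).
\]
This family attains every value and gradient at every interior point exactly once.

\begin{proposition}\label{p1}
Let $A$ satisfy (a)--(c). Then $\mathcal J_A$ is a diffeomorphism of $\R^3\times\Om_I$ onto a relatively open subset of $\Om_I\times\R\times\R^2$ which contains $\Om\times\R\times\R^2$.
\end{proposition}

Each linearized equation is determined up to a diffeomorphism depending on $t$. By Proposition \ref{p1} we can regard these diffeomorphisms together as one map of the variables $(x,s,p)$. We identify $\R^2$ with $\C$ and write $J(y_1,y_2)=(-y_2,y_1)$.

\begin{proposition}\label{p2}
Let $A_1,A_2$ satisfy (a)--(c), and let $\mathcal V$ be $\R^3$ or an open ball centered at $0$. Suppose that $\Lambda^\Gamma_{A_1}(f_t+\epsilon h)=\Lambda^\Gamma_{A_2}(f_t+\epsilon h)$ whenever $t\in\mathcal V$, $h\in C_c^\infty(\Gamma)$ and $|\epsilon|$ is small, depending on $t$ and $h$. Then on $\mathcal R=\mathcal J_{A_1}(\mathcal V\times\Om_I)$ there are a local diffeomorphism $\chi=(X,U,P):\mathcal R\to\Om_I\times\R\times\R^2$ and smooth real functions $\mu>0$, $\psi$, $\Psi$ such that
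\begin{align}
dU-P\cdot dX&=\mu\,(ds-p\cdot dx),\label{c1}\\
d\Psi-Q\cdot dX&=\psi\,(ds-p\cdot dx)-q\cdot dx,\label{c2}
\end{align}
where $q=JA_1(x,s,p)$ and $Q=JA_2(X,U,P)$. Moreover:
\begin{itemize}
\item[(i)] $X=x$, $U=s$ and $\Psi=0$ when $x\in I$.
\item[(ii)] $X(\cdot,0,0)$ extends to a smooth orientation preserving diffeomorphism of $\cOm$.
\item[(iii)] There is $K$ such that, for each fixed $(x,s)$, $X$ is a $K$-quasiregular function of $\zeta=p_1-ip_2$.
\end{itemize}
\end{proposition}

Equation \eqref{c1} says that $\chi$ is a contact transformation. For large data, $\zeta$ ranges over the whole plane while $X$ stays in $\Om$, so $X$ is independent of $p$ by Liouville's theorem. For small data and scalar conductivities, we show that $X-x$ vanishes to infinite order at $p=0$, and (iii) then forces it to vanish identically.

\subsubsection*{Earlier results}
For linear conductivities in the plane, uniqueness is due to Nachman \cite{Na} and to Astala and P\"aiv\"arinta \cite{AP}. Imanuvilov, Uhlmann and Yamamoto \cite{IUY} determined general second order operators from partial data. Their theorem is the only uniqueness result for an inverse problem that we use.

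Linearization of a nonlinear DN map goes back to Isakov \cite{Is}. Sun \cite{Su} recovered $\gamma(x,u)$, and Sun and Uhlmann \cite{SU} proved the planar full data result for $A=\sigma(x,u)\nabla u$ with $\sigma$ symmetric. Hervas and Sun \cite{HS} studied gradient dependent fluxes in the plane; see also the conjectures in \cite{Su05}. Mu\~noz and Uhlmann \cite{MU} recovered analytic $\gamma(u,\nabla u)$ and asked about non-analytic and $x$-dependent conductivities. Shankar \cite{Sh} treated smooth $\gamma(u,\nabla u)$ under a decay condition on $\gamma_s$ and left general $x$-dependence open.

Higher order linearization determines $\gamma(x,u,\nabla u)$ when it is holomorphic in $(u,\nabla u)$. This was shown in \cite{CFKKU} for $n\ge3$ and in \cite{LW} for $n=2$. Wu and Zhou \cite{WZ} extended \cite{LW} to partial data, assuming $\gamma(x,s,0)=1$ and keeping the holomorphy and boundary hypotheses.

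The closest work without analyticity is that of Lin \cite{Lin}, in dimensions $n\ge3$. There small local data determine a smooth flux near $(s,p)=(0,0)$ up to a gauge, which is a single diffeomorphism when the flux is independent of $s$. Theorem \ref{t3} shows that the last statement fails for $n=2$. Lin also compares the diffeomorphisms obtained by linearizing at different solutions, and uses unique continuation at $p=0$ as we do in Section \ref{s:thm}. Linearization at varying solutions was used for semilinear equations in \cite{JNS}.

We borrow several further ideas. The nodal argument in Section \ref{s:lin} is of Rad\'o--Kneser--Choquet type, as in \cite{AM}. Proposition \ref{p1} has an analogue for homeomorphic solutions of nonlinear Beltrami equations \cite{ACFJ}. Using solutions as coordinates is the idea of the Poisson embedding \cite{LLS}. Encoding a planar equation by a contact form and a $2$-form is classical, see \cite{KLR}.

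\section{Solutions with prescribed value and gradient}
In this section we prove Proposition \ref{p1}. We write $\p=\frac12(\p_1-i\p_2)$ and $\bp=\frac12(\p_1+i\p_2)$. A continuous map $F\in W^{1,2}_{\rm loc}$ on a planar domain is $K$-quasiregular if $|DF|^2\le K\det DF$ almost everywhere; constants are allowed. We use the following standard facts, for which see \cite{AIM}.
\begin{itemize}
\item[(Q1)] A quasiregular map is a holomorphic function composed with a quasiconformal homeomorphism. If it is nonconstant, then its zeros are isolated and have positive degree, it does not vanish to infinite order at any point, and it is unbounded when its domain is $\C$.
\item[(Q2)] A sequence of $K$-quasiregular maps bounded in $L^r(\Om)$, $r>1$, has a subsequence converging locally uniformly to a $K$-quasiregular map. (Their components solve uniformly elliptic equations in divergence form, so local bounds follow from \cite[Theorem 8.17]{GT}.)
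\item[(Q3)] (Bers and Nirenberg \cite{BN}.) If $G$ is locally Lipschitz in $\Om$ and $|\bp G|\le k|\p G|+C|G|$ almost everywhere, with $k<1$, then $G=e^\omega F$ with $F$ quasiregular and $\omega$ H\"older continuous on $\cOm$. The distortion of $F$ and the H\"older exponent and norm of $\omega$ are controlled by $k$, $C$ and $\Om$.
\end{itemize}

\subsection{Linear equations}\label{s:lin}
Consider an operator
\begin{equation}\label{L}
Lw=\dv(a\nabla w+bw),
\end{equation}
where $a,b$ are real and smooth on $\cOm$ and the symmetric part of $a$ is positive definite. The adjoint $L^*\phi=\dv(a^T\nabla\phi)-b\cdot\nabla\phi$ has no zeroth order term. By the maximum principle and the Fredholm alternative, the Dirichlet problems for $L^*$ and $L$ are uniquely solvable.

Let $Lz=0$ with $z=1$ on $\p\Om$. If $L^*\phi=-g\le0$ and $\phi|_{\p\Om}=0$, then $\phi\ge0$ and
\[
\int_\Om zg\,dx=-\int_{\p\Om}\nu\cdot a^T\nabla\phi\ge0.
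\]
Hence $z\ge0$, and $z>0$ by the strong maximum principle. If $Lw=0$, then $w/z$ solves an equation without zeroth order term, so the maximum principle and the Hopf lemma apply to $w/z$.

The difference of two solutions of the equation in \eqref{bvp} solves an equation of the form \eqref{L}, which gives uniqueness of $u_f$. The linearization at $u_f$ is also of this form, with $a=A_p$ and $b=A_s$ evaluated at $(x,u_f,\nabla u_f)$. By the implicit function theorem in H\"older spaces, $u_f$ depends smoothly on $f$. In particular $u_t(x)$ is smooth in $(t,x)$. Finally, (a) gives
\begin{equation}\label{sigma}
A(x,u,\nabla u)=\sigma\nabla u,\qquad \sigma=\int_0^1A_p(x,u,\lambda\nabla u)\,d\lambda,
\end{equation}
so $u_f$ itself solves such an equation with $b=0$.

We say that a continuous function has a \emph{saddle} at $y\in\Om$ if it vanishes at $y$ and has alternating strict signs on four short segments $\ell^1,\dots,\ell^4$ issuing from $y$ in cyclic order. We call these segments, without the point $y$, the \emph{arms}. Suppose that $Lw=0$, $w\not\equiv0$, and $w(y)=0$, $\nabla w(y)=0$. By unique continuation the Taylor series of $w$ at $y$ has a first nonzero term. This term has degree at least two and is harmonic after a linear change of variables. Hence $w$ has a saddle at $y$.

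\begin{lemma}\label{l:top}
Let $w\in C(\cOm)$ have boundary value $f_t$ with $t\ne0$. Assume that each component of $\{w\neq0\}\cap\Om$ has a boundary point at which $w\ne0$. Then there is no sequence $\varphi_n\in C(\cOm)$, converging uniformly to $w$, with the following property: $\varphi_n$ has a saddle at some $y_n\in\Om$, and each arm $\ell_n^j$ can be joined within $\{\varphi_n\ne0\}\cap\Om$ to a point $a_n^j$, where $a_n^j\to a^j\in\Om$ and $w(a^j)\ne0$.
\end{lemma}

\begin{proof}
Suppose there is such a sequence. One of the sets $\{f_t>0\}$ and $\{f_t<0\}$ is a possibly empty subarc of $I$, because a quadratic polynomial is convex or concave. After changing signs and relabeling the arms, we may assume that it is $\{f_t<0\}$, and that $w$ is negative at $a^2,a^4$ and positive at $a^1,a^3$.

By hypothesis each component of $\{w<0\}\cap\Om$ reaches the arc $\{f_t<0\}$. Every compact part of this arc has a collar on which $w<0$, so $\{w<0\}\cap\Om$ is connected. Thus $a^2$ and $a^4$ are joined by a path in $\Om$ on which $w<0$. Also $a^1$ and $a^3$ are joined to $I$ by paths on which $w>0$. For large $n$, the function $\varphi_n$ has the same signs on these paths and on the segments $[a^j,a^j_n]$.

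It follows that there is a Jordan curve in $\Om$ which coincides near $y_n$ with $\ell_n^2\cup\{y_n\}\cup\ell_n^4$, and on which $\varphi_n<0$ except at $y_n$. This curve separates $\ell_n^1$ from $\ell_n^3$ in the plane. But both of these arms are joined to the connected set $I\subset\p\Om$ by paths on which $\varphi_n>0$, and neither the paths nor $I$ meet the curve. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:cheb}
Let $L$ be as in \eqref{L}, and let $Lw=0$ with $w|_{\p\Om}=f_t$. For every $x\in\Om_I$, the linear map $t\mapsto(w(x),\nabla w(x))$ is an isomorphism of $\R^3$.
\end{lemma}

\begin{proof}
Suppose that $t\ne0$ and that $w$ and $\nabla w$ vanish at $x$. If $x\in\Om$, then $w$ has a saddle at $x$. The maximum principle for $w/z$ shows that Lemma \ref{l:top} applies, and $\varphi_n=w$ gives a contradiction. If $x\in I$, then $f_t=c\rho\,(\tau-\tau(x))^2$ with $c\neq0$. Hence $w$ has one sign, and $\p_\nu w(x)\ne0$ by the Hopf lemma.
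\end{proof}

\subsection{A modified gradient}
Conditions (a) and (b) imply
\begin{equation}\label{size}
A\cdot p\ge c(1+|p|)^{m-2}|p|^2,\qquad |A|\le C(1+|p|)^{m-2}|p|.
\end{equation}
The equation satisfied by the complex gradient $2\p u$ contains the term $A_s\cdot\nabla u$, which is too large for (Q3). We remove it by replacing the length of the gradient with the flux across the level curves. For a smooth solution $u$, set
\[
G=\frac{A(x,u,\nabla u)\cdot\nabla u}{|\nabla u|^2}\;2\p u,
\]
and $G=0$ where $\nabla u=0$. By \eqref{sigma}, $G$ is locally Lipschitz.

\begin{lemma}\label{l:G}
There are $k<1$ and $C$, depending only on the constants in (b) and (c), such that $|\bp G|\le k|\p G|+C|G|$ almost everywhere in $\Om$.
\end{lemma}

\begin{proof}
We have $DG=0$ almost everywhere on $\{G=0\}$, so we may work where $\nabla u\ne0$. Write locally $\nabla u=rn$, with $r>0$ and $n=(\cos\vartheta,\sin\vartheta)$. Put $e=Jn$, $N=A\cdot n$ and $T=A\cdot e$. Then $G=Ne^{-i\vartheta}$.

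We have $\p_eu=0$ and $\p_e\nabla u=(D^2u)e=r\nabla\vartheta$. The derivative of the vector field $A(x,u,\nabla u)$ in the direction $e$ is therefore
\[
W=rA_p\nabla\vartheta+A_xe,
\]
which does not contain $A_s$. The equation states that $n\cdot\p_nA=-e\cdot W$. Since $dn=e\,d\vartheta$, we obtain
\[
\p_eN=n\cdot W+T\p_e\vartheta,\qquad \p_nN=-e\cdot W+T\p_n\vartheta.
\]
Thus $\nabla N=JW+T\nabla\vartheta$, or
\[
\nabla\log N=J\sigma'\nabla\vartheta+N^{-1}JA_xe,\qquad \sigma'=N^{-1}(rA_p-TJ).
\]
By (b), (c) and \eqref{size}, the last term of the first formula is bounded, $\sigma'$ is bounded, and $\sigma'\xi\cdot\xi\ge c|\xi|^2$. The matrix with rows $\nabla\vartheta$ and $J\sigma'\nabla\vartheta$ has determinant $\sigma'\nabla\vartheta\cdot\nabla\vartheta$, which is comparable to the square of its norm. The differential of $\vartheta+i\log N=i\log G$ differs from it by a bounded matrix. Hence $|\bp\log G|\le k|\p\log G|+C$.
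\end{proof}

\subsection{Proof of Proposition \ref{p1}}
For $x\in\Om_I$ let $j_x(t)=(u_t(x),\nabla u_t(x))$. Lemma \ref{l:cheb} applied to the linearized equation shows that $j_x$ has invertible differential. Applied to $u_t-u_{t'}$, it shows that $j_x$ is injective. Hence $\mathcal J_A$ is a diffeomorphism onto a relatively open set. It remains to prove that $j_{x_0}$ is proper for $x_0\in\Om$, since its image is then open and closed in $\R^3$.

Suppose that $R_n=|t_n|\to\infty$ and that $j_{x_0}(t_n)$ is bounded. We pass to subsequences without changing notation. Thus $t_n/R_n\to t_*\ne0$. The functions $v_n=u_{t_n}/R_n$ are bounded by the maximum principle. They solve equations with fluxes $A_n=R_n^{1-m}A(x,R_ns,R_np)$, and \eqref{size} gives, uniformly in $n$,
\[
A_n\cdot p\ge c|p|^m-C,\qquad |A_n|\le C(1+|p|^{m-1}).
\]
Testing with $v_n$ minus an extension of its boundary value bounds $v_n$ in $W^{1,m}(\Om)$. The H\"older estimate up to the boundary \cite[Chapter 4, Theorem 1.1]{LU}, or Morrey's inequality if $m>2$, bounds $v_n$ in a H\"older space on $\cOm$. So $v_n\to w$ uniformly, with $w|_{\p\Om}=f_{t_*}$ and $w(x_0)=0$. The limit inherits the weak maximum and minimum principles on every subdomain, so it satisfies the hypothesis of Lemma \ref{l:top}.

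Let $G_n$ be $R_n^{1-m}$ times the modified gradient of $u_{t_n}$. By \eqref{size},
\begin{equation}\label{Gv}
c|\nabla v_n|^{m-1}-CR_n^{1-m}\le|G_n|\le C|\nabla v_n|^{m-1}+CR_n^{1-m}.
\end{equation}
Thus $G_n$ is bounded in $L^{m/(m-1)}(\Om)$, and $G_n(x_0)\to0$. By Lemma \ref{l:G}, (Q3) and (Q2), we have $G_n\to e^\omega F$ locally uniformly, where $\omega$ is continuous, $F$ is quasiregular and $F(x_0)=0$. If $F\equiv0$, then \eqref{Gv} shows that $w$ is constant, whereas $f_{t_*}$ is not. By (Q1), $x_0$ is therefore an isolated zero of $F$ of positive degree.

Consequently $G_n$ has zeros $y_n\to x_0$. By \eqref{Gv} there are also $r,\delta>0$ such that $\overline{B(x_0,4r)}\subset\Om$ and, for large $n$,
\[
|\nabla v_n|\ge\delta\quad\text{when }r\le|x-x_0|\le3r.
\]
The functions $\varphi_n=v_n-v_n(y_n)$ converge uniformly to $w$. By \eqref{sigma}, $\varphi_n$ has a saddle at $y_n$. By the maximum principle, each arm can be joined within $\{\varphi_n\ne0\}$ to the circle $|x-x_0|=2r$. From there we follow the gradient line of $|\varphi_n|$ for length $r$. We arrive at a point $a_n^j$ of the closed annulus with $|\varphi_n(a_n^j)|\ge\delta r$. Along a subsequence $a_n^j\to a^j$, and $|w(a^j)|\ge\delta r$. This contradicts Lemma \ref{l:top}. \qed

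\section{Proof of Proposition \ref{p2}}
We first compare two linear equations. We then let the linearization point vary, and finally study the dependence of $X$ on $p$.

\subsection{The linearized equations}
We use the following form of \cite[Theorem 1.1]{IUY}. Let $\Gamma'\subset\p\Om$ be nonempty and open, and let $P_j=\Delta_{g_j}+{}$lower order terms, $j=1,2$, have smooth coefficients on $\cOm$. Assume that $g_1-g_2$ and its normal derivative vanish on $\Gamma'$. Assume also that the $H^1$ solutions of $P_jw=0$ vanishing on $\p\Om\setminus\overline{\Gamma'}$ have the same sets of Cauchy data $(w,\p_{\nu_{g_j}}w)|_{\Gamma'}$. Then there are a $C^8$ diffeomorphism $\Phi$ of $\cOm$ and nowhere vanishing $C^6$ functions $\mu,\kappa$, with $\Phi=\Id$ and $\mu=1$ on $\Gamma'$, such that
\begin{equation}\label{iuy}
\big[P_2\big((\mu w)\circ\Phi^{-1}\big)\big]\circ\Phi=\kappa\,P_1w\quad\text{for all }w\in C^\infty(\cOm).
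\end{equation}

For $L_j$ as in \eqref{L}, define the $1$-form $B_jw=J(a_j\nabla w+b_jw)\cdot dx$. Then $dB_jw=(L_jw)\,dx_1\wedge dx_2$, and the pullback of $B_jw$ to $\p\Om$ is the flux $\nu\cdot(a_j\nabla w+b_jw)$ times arc length. Let $w_j^h$ solve $L_jw=0$ with boundary value $h$.

\begin{lemma}\label{l:iuy}
Suppose that $w_1^h$ and $w_2^h$ have the same flux on $\Gamma$ for all $h\in C_c^\infty(\Gamma)$. Then there are a smooth diffeomorphism $\Phi$ of $\cOm$ and real $\mu,\psi\in C^\infty(\Om_I)$, with $\mu>0$ and with $\Phi=\Id$, $\psi=0$ on $I$, such that for all $h=f_t$,
\begin{equation}\label{lin}
w_2^h\circ\Phi=\mu w_1^h,\qquad \Phi^*B_2w_2^h=B_1w_1^h+d(\psi w_1^h)\quad\text{in }\Om_I.
\end{equation}
\end{lemma}

\begin{proof}
Write $a_j=S_j+\lambda_jJ$ with $S_j$ symmetric. Choose a metric $g_j$ conformal to $S_j^{-1}$ for which $\p\Om$ has Euclidean arc length and zero geodesic curvature. This only prescribes the value and normal derivative of the conformal factor on $\p\Om$. Then $L_j$ is a positive multiple of $\Delta_{g_j}$ plus lower order terms, and the flux is
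\[
\sqrt{\det S_j}\,\p_{\nu_{g_j}}w-\lambda_j\p_{J\nu}w+(b_j\cdot\nu)w.
\]
The map $h\mapsto\p_{\nu_{g_j}}w_j^h$ is a pseudodifferential operator with principal symbol $|\xi|$, see \cite{LeU}. Comparing the real and imaginary parts of the principal symbols of the flux maps gives $\det S_1=\det S_2$ and $\lambda_1=\lambda_2$ on $\Gamma$. Therefore $\p_{\nu_{g_1}}w_1^h-\p_{\nu_{g_2}}w_2^h=ch$ on $\Gamma$, with $c=(b_2-b_1)\cdot\nu/\sqrt{\det S_1}$.

Let $\Theta$ be a diffeomorphism of $\cOm$ which fixes $\p\Om$ pointwise and matches the boundary normal coordinates of $g_1$ with those of $g_2$. By the choice of the metrics, $\Theta^*g_2-g_1$ and its normal derivative vanish on $\p\Om$. Choose a smooth $\eta$ with $\eta=0$ and $\p_{\nu_{g_1}}\eta=c$ on $\p\Om$. The functions $e^\eta(w_2^h\circ\Theta)$ solve an equation with principal part $\Delta_{\Theta^*g_2}$, and have the same Cauchy data on $\Gamma$ as $w_1^h$. Take an open arc $\Gamma'$ with $\overline I\subset\Gamma'\Subset\Gamma$. An $H^{1/2}$ function supported in $\overline{\Gamma'}$ is a limit of functions in $C_c^\infty(\Gamma)$, so the theorem quoted above applies.

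Undoing $\Theta$ and $e^\eta$, we obtain \eqref{iuy} with $L_j$ in place of $P_j$. The map $\Phi$ is conformal from $g_1$ to $g_2$, hence smooth on $\cOm$. Uniqueness for the Dirichlet problem gives the first identity in \eqref{lin}. Taking $h=\rho$ shows that $\mu$ is smooth and positive on $\Om_I$.

Define a first order operator on $\Om_I$ by
\begin{equation}\label{E}
Ew=\Phi^*B_2\big((\mu w)\circ\Phi^{-1}\big)-B_1w.
\end{equation}
By \eqref{iuy}, $dEw=\kappa'(L_1w)\,dx_1\wedge dx_2$ for a function $\kappa'$ independent of $w$. The pullback of $Ew$ to $I$ vanishes for $w=w_1^{f_t}$. At each point it depends only on $w$ and $\nabla w$, so by Lemma \ref{l:cheb} it vanishes for every $w$. Stokes' theorem gives $\int_\Om\kappa'L_1w\,dx=0$ for all smooth $w$ with compact support in $\Om_I$. Extend the coefficients smoothly across $I$ and extend $\kappa'$ by zero. Then $L_1^*\kappa'=0$ across $I$, and unique continuation gives $\kappa'=0$.

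Thus $dEw=0$ for all $w$. The second order terms of this identity show that $Ew=\psi\,dw+w\alpha$ for a function $\psi$ and a $1$-form $\alpha$. The first order terms then show that $\alpha=d\psi$. So $Ew=d(\psi w)$. Since this pulls back to zero on $I$ for all $w$, we have $\psi=0$ on $I$.
\end{proof}

\subsection{The contact transformation}
Let $u_j(t,x)$ be the solution for $A_j$ with boundary value $f_t$, and let $w_j^k=\p_{t_k}u_j$, $k=0,1,2$. For each $t\in\mathcal V$, the linearizations at $u_1(t,\cdot)$ and $u_2(t,\cdot)$ satisfy the hypothesis of Lemma \ref{l:iuy}. We choose $\Phi_t,\mu_t,\psi_t$ accordingly.

We claim that these are smooth in $(t,x)\in\mathcal V\times\Om_I$. Since $w_j^0>0$ on $\Om_I$, the maps $H_j=(w_j^1/w_j^0,\,w_j^2/w_j^0)$ are smooth in $(t,x)$. Each $D_xH_j$ is invertible, since otherwise a nontrivial combination of the $w_j^k$ would vanish together with its gradient at a point, contrary to Lemma \ref{l:cheb}. By \eqref{lin},
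\[
H_2(t,\Phi_t(x))=H_1(t,x).
\]
Let $c:[0,1]\to\Om_I$ be a smooth path with $c(0)\in I$. Then $y(\lambda)=\Phi_t(c(\lambda))$ solves
\[
\dot y=D_xH_2(t,y)^{-1}D_xH_1(t,c)\,\dot c,\qquad y(0)=c(0).
\]
The coefficients are smooth and extend smoothly across $I$. Locally, $c$ can be chosen to depend smoothly on its endpoint $x=c(1)$. Uniqueness and smooth dependence for ordinary differential equations show that $\Phi_t(x)$ is smooth in $(t,x)$. So are $\mu=(w_2^0\circ\Phi_t)/w_1^0$ and the coefficient $\psi$ of the operator \eqref{E}.

On $\mathcal V\times\Om_I$ consider the diffeomorphism $\widetilde\Phi(t,x)=(t,\Phi_t(x))$ and the $1$-forms
\[
\theta_j=du_j-\nabla u_j\cdot dx=\sum_kw_j^k\,dt_k,\qquad \beta_j=JA_j(x,u_j,\nabla u_j)\cdot dx.
\]
The first identity in \eqref{lin} gives $\widetilde\Phi^*\theta_2=\mu\theta_1$. Put
\[
\alpha=\widetilde\Phi^*\beta_2-\beta_1+\psi\theta_1.
\]
The equations give $d\beta_j=\sum_kdt_k\wedge B_jw_j^k$. Hence, modulo the forms $dt_k\wedge dt_l$,
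\[
d\alpha\equiv\sum_kdt_k\wedge\big(\Phi_t^*B_2w_2^k-B_1w_1^k-d_x(\psi w_1^k)\big)=0
\]
by the second identity in \eqref{lin}. Thus $d\alpha=\sum c_{kl}\,dt_k\wedge dt_l$, and the $c_{kl}$ are independent of $x$ because $d\alpha$ is closed. The pullback of $\alpha$ to $\mathcal V\times I$ vanishes, since there $\widetilde\Phi=\Id$, $\psi=0$, and the two fluxes agree. Therefore $d\alpha=0$.

The pullback of $\alpha$ to $\{0\}\times\Om_I$ also vanishes, since $u_j(0,\cdot)=0$. As $\mathcal V$ is convex, $\alpha=d\Psi$ with $\Psi=0$ on $\{0\}\times\Om_I$. It follows that $\Psi=0$ on $\mathcal V\times I$.

Now set $\chi=\mathcal J_{A_2}\circ\widetilde\Phi\circ\mathcal J_{A_1}^{-1}$, and transfer $\mu,\psi,\Psi$ to $\mathcal R$ by $\mathcal J_{A_1}$. The identities $\widetilde\Phi^*\theta_2=\mu\theta_1$ and $\alpha=d\Psi$ become \eqref{c1} and \eqref{c2}. Property (i) holds by construction. Property (ii) holds because $X(\cdot,0,0)=\Phi_0$, and $\Phi_0$ fixes a boundary arc.

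\subsection{Dependence on the gradient}
On $(x,s,p)$-space, let $\theta=ds-p\cdot dx$, $\beta_j=JA_j\cdot dx$ and $\mathcal D=\ker\theta$. By \eqref{c1}, $d\chi$ maps $\mathcal D$ isomorphically onto $\mathcal D$. Differentiating \eqref{c1} and \eqref{c2} gives
\begin{equation}\label{forms}
\chi^*d\theta=\mu\,d\theta,\qquad\chi^*d\beta_2=d\beta_1-\psi\,d\theta\qquad\text{on }\mathcal D.
\end{equation}
For $v\in\R^2$ write $\hat v=v\cdot\p_p\in\mathcal D$, and let $M_j=J\p_pA_j$. For $\eta\in\mathcal D$ we have
\[
d\theta(\hat v,\eta)=-v\cdot dx(\eta),\qquad d\beta_j(\hat v,\eta)=M_jv\cdot dx(\eta).
\]
Fix a point of $\mathcal R$. We evaluate $M_1$ at this point and $M_2$ at its image, and put $Y=\p_pX$. Given $v'\in\R^2$, choose $\eta\in\mathcal D$ with $d\chi(\eta)=\widehat{v'}$. Evaluating \eqref{forms} on $(\hat v,\eta)$ gives, for all $v$,
\[
v'\cdot Yv=-\mu\,v\cdot dx(\eta),\qquad -M_2v'\cdot Yv=(M_1+\psi)v\cdot dx(\eta).
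\]
We use the first identity with $(M_1+\psi)v$ in place of $v$, and obtain
\begin{equation}\label{inter}
\mu M_2^TY=Y(M_1+\psi).
\end{equation}

Write $\p_pA_j=S_j+\lambda_jJ$ with $S_j$ symmetric. Then $M_1=JS_1-\lambda_1$ and $M_2^T=-S_2J-\lambda_2$. The matrices $JS_1$ and $S_2J$ have zero trace and positive determinant, hence no real eigenvalues. By \eqref{inter} the kernel of $Y$ is invariant under $M_1$, so $Y$ is zero or invertible.

Suppose that $Y$ is invertible. Comparing traces in \eqref{inter} cancels the scalar terms and leaves $-\mu S_2JY=YJS_1$. Put $Y'=S_2^{-1/2}YS_1^{-1/2}$. The identity $S^{1/2}JS^{1/2}=\sqrt{\det S}\,J$ gives
\[
-\mu\sqrt{\det S_2}\,JY'=\sqrt{\det S_1}\,Y'J.
\]
Taking determinants shows that the two positive scalar factors are equal. Thus $Y'$ anticommutes with $J$, so it is a multiple of a reflection. By (b), the ratio of the eigenvalues of each $S_j$ is uniformly bounded. Hence $|Y|^2\le-K\det Y$ with a uniform $K$, and this holds also when $Y=0$. This is (iii). \qed

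\section{Proofs of the theorems}\label{s:thm}
Let $D_l=\p_{x_l}+p_l\p_s$, $l=1,2$. Write $DU$ and $D\Psi$ for the vectors with components $D_lU$ and $D_l\Psi$, and $DX$ for the matrix with columns $D_lX$. Evaluating \eqref{c1} and \eqref{c2} on $\p_p$ and on $D_l$ gives
\begin{gather}
d_pU=P\cdot d_pX,\qquad d_p\Psi=Q\cdot d_pX,\label{vert}\\
(DX)^TP=DU,\qquad (DX)^TQ=q+D\Psi.\label{hor}
\end{gather}
We will use the identity $M^TJ=(\det M)JM^{-1}$ for invertible $2\times2$ matrices $M$, and the following form of unique continuation.
\begin{itemize}
\item[(UC)] Let $W\subset\Om_I$ be connected and relatively open, with $W\cap I\ne\emptyset$. Suppose that $\nabla v'=J\sigma\nabla v$ in $W$, where $v,v',\sigma$ are smooth and $\sigma$ has positive definite symmetric part. If $v$ and $v'$ are constant on $W\cap I$, then they are constant in $W$.
\end{itemize}
Indeed, $\dv(\sigma\nabla v)=0$, and both the tangential and the conormal derivative of $v$ vanish on $W\cap I$. The case $\sigma=\Id$ covers holomorphic functions.

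\subsection{The case of large data}
We prove Theorem \ref{t1}. Apply Proposition \ref{p2} with $\mathcal V=\R^3$. By Proposition \ref{p1}, $\mathcal R$ contains $\Om\times\R\times\R^2$. For fixed $(x,s)\in\Om\times\R$, the map $\zeta\mapsto X$ is quasiregular and bounded on $\C$, so it is constant by (Q1). By \eqref{vert}, $U$ and $\Psi$ are also independent of $p$.

It follows that the isomorphism $d\chi:\mathcal D\to\mathcal D$ preserves the span of $\p_{p_1},\p_{p_2}$. The induced map on the quotient is $DX=X_x+X_s\otimes p$, which is therefore invertible for every $p\in\R^2$. Its determinant is the affine function $\det X_x+p\cdot(\operatorname{adj}X_x)X_s$. Since this has no zeros, $X_x$ is invertible and $X_s=0$. Thus $X=\Phi(x)$, where $\Phi$ is the diffeomorphism in Proposition \ref{p2}(ii). Now \eqref{hor} reads
\begin{equation}\label{point}
J(\Phi^*A_2)(x,U,DU)=JA_1(x,s,p)+D\Psi.
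\end{equation}

Let $x_0\in I$ and $s\in\R$. There is $t$ with $f_t(x_0)=s$, so $(x_0,s,p)\in\mathcal R$ for some $p$. As $\mathcal R$ is relatively open, $U(x,s)$ and $\Psi(x,s)$ extend smoothly to $\Om_I\times\R$, with $U=s$ and $\Psi=0$ on $I\times\R$. Setting $p=0$ in \eqref{point} and using (a) as in \eqref{sigma}, we obtain $\nabla_x\Psi=J\sigma\nabla_xU$ with $\sigma$ as in (UC). Hence $U=s$ and $\Psi=0$. Then \eqref{point} gives $A_1=\Phi^*A_2$, and by continuity this holds up to the boundary.

We know that $\Phi=\Id$ on $I$. For $h\in C_c^\infty(\Gamma)$, let $w_j^h$ solve the equation linearized at $0$ with boundary value $h$. Then $w_1^h$ and $w_2^h\circ\Phi$ solve the same equation and have the same Cauchy data on $I$, so they coincide. Thus $h\circ\Phi=h$ for all such $h$, and $\Phi|_\Gamma=\Id$.

Finally, suppose that $A_j=\gamma_jp$. Differentiating $A_1=\Phi^*A_2$ in $p$ at $p=0$ shows that $D\Phi$ is conformal. So $\Phi$ is holomorphic, and $\Phi=\Id$ by (UC). Hence $\gamma_1=\gamma_2$. \qed

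\subsection{The case of small data}
We prove Theorem \ref{t2}. Let $\kappa$ be a smooth cutoff equal to $1$ near $0\in\R^3$, and replace $\gamma_j$ by
\[
\gamma_j(x,0,0)+\kappa(s/\epsilon_0,p/\epsilon_0)\big(\gamma_j(x,s,p)-\gamma_j(x,0,0)\big).
\]
For small $\epsilon_0$ the new conductivities are positive, and $A_j=\gamma_jp$ satisfies (a)--(c) with $m=2$. Sufficiently small solutions are unchanged. So Proposition \ref{p2} applies with $\mathcal V$ a small ball. Since $q=\gamma_1Jp$ and $Q=\gamma_2(X,U,P)JP$, we have
\begin{equation}\label{orth}
p\cdot q=0,\qquad P\cdot Q=0.
\end{equation}

Let $x_*\in\Om\cup\Gamma$. We may choose $I$ so that $x_*\in\Om_I$. Let $W$ be a connected relatively open neighborhood of $x_*$ which meets $I$ and has compact closure in $\Om_I$. The set $\mathcal R$ is a neighborhood of $\Om_I\times\{(0,0)\}$. Choose $\epsilon>0$ so that $\mathcal R$ contains $W\times\{|s|<\epsilon\}\times\{|p|<\epsilon\}$ and $\det X_x>0$ there, which is possible by (ii). We work on this set and write $\gamma^0(x,s)=\gamma_1(x,s,0)$. The notation $O(|p|^k)$ refers to the Taylor series at $p=0$, at every $(x,s)$.

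\medskip
\emph{Step 1: the set $p=0$.} At $p=0$, \eqref{hor} gives $\nabla_x\Psi=J\sigma\nabla_xU$ with $\sigma=\gamma_2(\det X_x)X_x^{-1}X_x^{-T}$. By (i) and (UC), $U=s$ and $\Psi=0$ at $p=0$, and then $P=Q=0$ there. By \eqref{vert}, $U-s$ and $\Psi$ are $O(|p|^2)$. With $X_x$ evaluated at $p=0$, \eqref{hor} now gives
\[
P=X_x^{-T}p+O(|p|^2),\qquad Q=\gamma^0X_x^{-T}Jp+O(|p|^2).
\]
By \eqref{orth}, $X_x^{-T}$ preserves orthogonality. So $X(\cdot,s,0)$ is holomorphic, and $X(x,s,0)=x$ by (i) and (UC).

\medskip
\emph{Step 2: the Taylor series at $p=0$.} Put $\xi=X-x$ and $\eta=U-s$. Equations \eqref{vert} and \eqref{hor} become
\begin{gather}
d_p\eta=P\cdot d_p\xi,\qquad d_p\Psi=Q\cdot d_p\xi,\label{v2}\\
P_l-p_l=D_l\eta-P\cdot D_l\xi,\qquad Q_l-q_l=D_l\Psi-Q\cdot D_l\xi.\label{h2}
\end{gather}
Suppose that $\xi=O(|p|^k)$ for some $k\ge1$. By Step 1 this is true for $k=1$. Since $P$ and $Q$ are $O(|p|)$, these equations show that $\eta$, $\Psi$, $P-p$ and $Q-q$ are $O(|p|^{k+1})$.

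Let $\xi_k$ be the term of degree $k$ in $\xi$, regarded as complex valued. Let $Z$ be the term of degree $k+1$ in $\eta+i\Psi/\gamma^0$. We have $\zeta y=p\cdot y+i\,Jp\cdot y$ for $y\in\R^2=\C$, so \eqref{v2} gives $d_pZ=\zeta\,d_p\xi_k$. Hence $d\zeta\wedge d_p\xi_k=0$, and there is a smooth function $c(x,s)$ with
\[
\xi_k=c\,\zeta^k,\qquad Z=\frac{k}{k+1}\,c\,\zeta^{k+1}.
\]
By \eqref{h2}, the term of degree $k+1$ in $(P_l-p_l)+i(Q_l-q_l)/\gamma^0$ is
\[
E_l=\p_{x_l}Z-\zeta\,\p_{x_l}\xi_k+i(\im Z)\,\p_{x_l}\log\gamma^0.
\]
By \eqref{orth}, $(P-p)\cdot q+p\cdot(Q-q)=O(|p|^{2k+2})$. The term of degree $k+2$ must vanish, and so
\[
0=\sum_l\big((Jp)_l\re E_l+p_l\im E_l\big)=\im\big[\zeta(E_1+iE_2)\big].
\]
Here, with $\bp$ acting in $x$,
\[
(k+1)\,\zeta(E_1+iE_2)=\big(kc\,\bp\log\gamma^0-2\bp c\big)\zeta^{k+2}-k\bar c\,(\bp\log\gamma^0)\,\zeta\bar\zeta^{\,k+1}.
\]
The two monomials on the right and their conjugates are linearly independent. Therefore $2\bp c=kc\,\bp\log\gamma^0$, which says that $c\,(\gamma^0)^{-k/2}$ is holomorphic in $x$. (A $\bp$-equation of this type also appears in \cite{LW}.) By (i), $c=0$ on $W\cap I$, so $c=0$ by (UC). Thus $\xi=O(|p|^{k+1})$. By induction, $\xi$ vanishes to infinite order at $p=0$.

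\medskip
\emph{Step 3: conclusion.} For fixed $(x,s)$, $\xi$ is quasiregular in the disc $|\zeta|<\epsilon$ by (iii). Hence $\xi=0$ by Step 2 and (Q1). Then \eqref{v2} gives $\eta=\Psi=0$, and \eqref{h2} gives $P=p$ and $Q=q$. So $\gamma_1=\gamma_2$ near $(x_*,0,0)$. \qed

\subsection{The counterexample}
We prove Theorem \ref{t3}. Fix a nonzero real $\phi\in C_c^\infty(\Om)$. By the inverse function theorem, the formula
\begin{equation}\label{ex}
A\big(x,\;p-(p_1^2-p_2^2)\nabla\phi(x)\big)=p-2p_1p_2\,J\nabla\phi(x)
\end{equation}
defines a smooth flux for small gradients, which is real analytic in the gradient. It equals $p$ outside the support of $\phi$, and
\[
A(x,p)=p+(p_1^2-p_2^2)\nabla\phi-2p_1p_2J\nabla\phi+O(|p|^3).
\]
In particular $A_{pp}(\cdot,0)\not\equiv0$. Cutting off $A-p$ outside a small disc in $p$ gives a flux satisfying (a)--(c) with $m=2$.

Let $u$ be harmonic with small boundary value $f$. Put $p=\nabla u(z)$ and $\zeta=p_1-ip_2$. If $v$ is a local harmonic conjugate of $u$, then $d(u+iv)=\zeta\,dz$. Define $Z=Z(z)$ by
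\[
Z=z+2\phi(Z)\zeta(z).
\]
By the contraction principle this has a unique solution, which is $C^1$-close to the identity and equals $z$ outside the support of $\phi$. So $z\mapsto Z$ is a diffeomorphism of $\cOm$. Define functions $U$ and $V$ of $Z$ by
\[
U+iV=u(z)+iv(z)+\phi(Z)\zeta(z)^2.
\]
The function $U$ is defined globally and $V$ locally. Since $dz=dZ-2\zeta\,d\phi-2\phi\,d\zeta$, the terms containing $d\zeta$ cancel, and
\[
d(U+iV)=\zeta\,dZ-\zeta^2\,d\phi(Z).
\]
In the variable $Z$, the real and imaginary parts of this identity are
\[
\nabla U=p-(p_1^2-p_2^2)\nabla\phi,\qquad \nabla V=Jp+2p_1p_2\nabla\phi.
\]
By \eqref{ex}, $\nabla V=JA(Z,\nabla U)$, and so $\dv A(Z,\nabla U)=0$. Near $\p\Om$ we have $U=u$ and $A=p$. Hence $U$ is the solution of \eqref{bvp} with boundary value $f$, and $\Lambda_A^{\p\Om}(f)=\p_\nu u$. \qed

\end{document}
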